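\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\df}[1]{\textbf{#1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\title{A Sharp Phase Transition for Two-stage Bootstrap Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In two-stage bootstrap percolation on $\Z^2$, state $1$ spreads on state $0$, and state $2$ spreads on state $1$, both with threshold two. Initially, $1$s and $2$s have small densities $p$ and $q$. For the standard variant, we prove that the phase transition is sharp: there is a constant $\alpha_c$ such that the final density of $2$s tends to $1$ if $\limsup q/p^2<\alpha_c$, and the final density of $0$s tends to $1$ if $\liminf q/p^2>\alpha_c$. The constant is the critical intensity of a continuum oriented percolation model. The previous bounds were a factor $(\log(1/p))^2$ apart. Throughout the first regime, the origin enters state $2$ at time $\exp((\pi^2/18+o(1))/q)$. For the modified variant, we show that the transition is at $q$ of order $p^2/\log(1/p)$. Both threshold results also hold for polluted bootstrap percolation, where they improve on the known bounds.
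\end{abstract}

\section{Introduction}

\subsection{Background and setup}

\emph{Two-stage bootstrap percolation}, introduced by Fang, Gravner and Sivakoff \cite{FGS}, models one growth process that feeds on another. The configuration at time $t=0,1,\ldots$ is $\xi_t\in\{0,1,2\}^{\Z^2}$. Initially the sites are independent, and each is a $1$ with probability $p>0$, a $2$ with probability $q>0$, and a $0$ otherwise. In the \emph{standard variant}, all sites are updated simultaneously as follows:
\begin{itemize}
\item[(D0)] a $0$ becomes a $1$ if at least two of its four neighbors are $1$s;
\item[(D1)] a $1$ becomes a $2$ if at least two of its four neighbors are $2$s;
\item[(D2)] there are no other changes.
\end{itemize}
In the \emph{modified variant}, (D0) requires a horizontal and a vertical neighbor in state $1$. Neither variant is monotone, since $2$s obstruct the $1$s that they later need.

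With $q=0$ we get ordinary bootstrap percolation. Aizenman and Lebowitz \cite{AL} found its exponential time scale, and Holroyd \cite{Hol} proved that the origin is occupied at time $\exp((\lambda+o(1))/p)$, with $\lambda=\pi^2/18$ for the standard rule and $\lambda=\pi^2/6$ for the modified one.

If we keep $q>0$ but drop (D1), we get \emph{polluted bootstrap percolation}. For the standard rule, Gravner and McDonald \cite{GM} proved that $1$s prevail if $q\le cp^2$ and $0$s prevail if $q\ge Cp^2$, for a small constant $c$ and a large constant $C$. For the modified rule, Gravner, Holroyd, Lee and Sivakoff \cite{GHLS} obtained the same conclusions for
\[
q\le \frac{p^2}{\log(1/p)(\log\log(1/p))^4}\qquad\text{and}\qquad q\ge\frac{Cp^2}{\log(1/p)},
\]
and asked whether the iterated logarithm is needed. See \cite{GH,GHS} for higher dimensions.

The main theorem on the two-stage dynamics is \cite[Theorem 1.4]{FGS}. It states that when $q\ll p^2/(\log(1/p))^2$, most sites end as $2$s in the standard variant and as $1$s in the modified one. Most sites remain $0$s when $q\gg p^2$ and $q\gg p^2/\log(1/p)$, respectively. The first open problem in \cite{FGS} concerns the gaps between these bounds, and in particular whether the standard variant has an intermediate phase dominated by $1$s. The second asks whether the $2$s arrive by time $\exp(C/q)$.

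\subsection{Main results}

All limits are taken as $(p,q)\to(0,0)$. The constant $\alpha_c\in[12/5,\infty)$ is the critical intensity of a continuum percolation model, defined in Section~\ref{sec:stair}.

\begin{theorem}\label{thm:main}
Consider the standard variant. If $\limsup q/p^2<\alpha_c$, then
\[\P(\text{the origin is eventually in state }2)\to1.\]
If $\liminf q/p^2>\alpha_c$, then
\[\P(\text{the origin is always in state }0)\to1.\]
\end{theorem}

Thus there is no intermediate phase, except possibly at $q=(\alpha_c+o(1))p^2$. Let $T_2$ be the first time the origin is in state $2$. To leading exponential order, the $2$s lose no time by having to wait for the $1$s.

\begin{theorem}\label{thm:time}
In the standard variant, if $\limsup q/p^2<\alpha_c$, then $q\log T_2\to\pi^2/18$ in probability.
\end{theorem}

\begin{theorem}\label{thm:mod}
There is a constant $c_0>0$ such that, in the modified variant, $q\le c_0p^2/\log(1/p)$ implies
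\[\P(\text{the final state of the origin is }1)\to1.\]
\end{theorem}

This is optimal up to the constant. Indeed, a site that is ever a $1$ is also eventually a $1$ in the polluted model, so $0$s prevail for $q\ge Cp^2/\log(1/p)$ by \cite[Theorem 1.1]{GHLS}.

These three theorems also hold if (D1) requires a horizontal and a vertical neighbor in state $2$, with $\pi^2/6$ replacing $\pi^2/18$. The only change is in Lemma~\ref{lem:cost}. Our proofs also sharpen the theorem of \cite{GM} and answer the question from \cite{GHLS}.

\begin{theorem}\label{thm:poll}
In standard polluted bootstrap percolation, the probability that the origin is eventually a $1$ tends to $1$ if $\limsup q/p^2<\alpha_c$, and to $0$ if $\liminf q/p^2>\alpha_c$. In the modified polluted model it tends to $1$ if $q\le c_0p^2/\log(1/p)$.
\end{theorem}

\subsection{Organization and main ideas in the proofs}

A region that resists the $1$s needs a $2$ at or next to each convex corner, and no $1$s along its sides. This picture goes back to \cite{GM}. For the standard rule, on the scale $1/p$, the boundary of such a region is made of monotone staircases through a marked Poisson process. We study these in Section~\ref{sec:stair}. Below $\alpha_c$ we prove exponential decay, by adapting the method of Duminil-Copin and Tassion \cite{DCT}. Above $\alpha_c$ the difficulty is that two crossing staircases can be spliced in only one of the two possible ways. We compress a half-plane to produce bent staircases, whose translates cross in the right way. In Section~\ref{sec:block} we assemble these into a shell around the origin, which we close with fortresses as in \cite{FGS}; see also \cite{GHS,GS}.

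In Section~\ref{sec:elim} we show that the $1$s spread when $q$ is small. In the standard variant, a long contour that stops them must contain a long staircase. In the modified variant, the chimneys identified in \cite{GHLS} create too many contours for a direct count. We get the right order by forgetting the exact position of each short side that does not end at a $2$. The use of boxes at three scales comes from \cite{FGS}, and our removal of the last $0$s is a version of their frame argument.

In Section~\ref{sec:occ} we ignite the $2$s. We use Holroyd's critical droplet \cite{Hol}, with its $2$s spaced so that $1$s can sweep through it. It is started by a slow fuse, patterned on the ignition region of \cite{FGS}. We then show that the $2$s do not catch up with the $1$s. Section~\ref{sec:disc} treats a competition rule and lists what remains open.

\section{Preliminaries}

Distances and diameters are in the $\ell^\infty$ norm unless stated otherwise. Paths take nearest-neighbor steps, while $*$-paths may also take diagonal ones. Positive constants $c,C$ may change from line to line and do not depend on $p$ or $q$, which we always assume to be small.

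We use the Harris--FKG inequality for product measures and Poisson processes, and the Mecke formula; see \cite{LP}. We also use the following theorem from \cite{LSS}. For any $\rho<1$, a site percolation with a given finite range of dependence, and with marginals close enough to $1$, dominates independent percolation of density $\rho$. The usual contour estimates therefore apply to it.

Let $B$ be the set of initial $2$s. Independently declare each initial $1$ \df{secondary} with probability $p$, and let $A$ be the set of the other initial $1$s. The secondary $1$s are reserved for nucleation, a form of sprinkling also used in \cite{GH}.

For $Y\subset\Z^2$, a rectangle $R$ is \df{$Y$-spanned} if standard bootstrap percolation started from $Y\cap R$ fills $R$. Let $Y^{(h)}$ be the union of the $Y$-spanned rectangles with longest side at most $h$. A site is \df{calm} (for $Y$ and $h$) if it lies in no $Y$-spanned rectangle with longest side in $(h,2h+1]$. For an $a\times b$ rectangle put $k(R)=\lceil(a+b)/2\rceil$. At most $Ck^3$ rectangles with $k(R)=k$ contain or neighbor a given site. The next lemma collects standard facts in the spirit of \cite{AL}.

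\begin{lemma}\label{lem:rect}
A calm site with two neighbors in $Y^{(h)}$ belongs to $Y^{(h)}$. A calm site lies in at most one maximal rectangle among those that define $Y^{(h)}$. If $Y$ has product law with density $\rho$ and $k(R)=k$, then $\P(R\text{ is $Y$-spanned})\le(ek\rho)^k$.
\end{lemma}

\begin{proof}
If two spanned rectangles with sides at most $h$ are within $\ell^1$-distance $2$, the smallest rectangle containing both is spanned and has sides at most $2h+1$. This gives the first two claims. Bootstrap percolation does not increase the perimeter, so a spanned $R$ contains at least $k$ sites of $Y$. Finally, $|R|\le k^2$ and $\binom{k^2}{k}\le(ek)^k$.
\end{proof}

\section{Staircase percolation}\label{sec:stair}

A \df{marked point} is a point of $\mathbb R^2$ with six positive marks $a_0,a_1,a_2,b_0,b_1,b_2$. It \df{accepts} $(u,v)\in[0,\infty)^2$ if
\begin{equation}\label{eq:accept}
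\min(a_i,a_{i+1})\ge u\quad\text{and}\quad\min(b_j,b_{j+1})\ge v\qquad\text{for some }(i,j)\in\{(0,0),(1,0),(0,1)\}.
\end{equation}
A finite or infinite sequence $x^0,x^1,\ldots$ of marked points is a \df{staircase} if its steps $(u_l,v_l)=x^l-x^{l-1}$ have positive coordinates and each $x^l$ accepts $(u_l,v_{l+1})$. A missing step at either end counts as zero. The \df{extent} of a staircase is $\sum_l(u_l+v_l)$.

Points represent $2$s, and marks represent distances to the nearest $1$ along three rows and three columns. A wall needs two adjacent lines free of $1$s. The three options in \eqref{eq:accept} are the positions of a corner relative to the $2$ that supports it.

Take a Poisson process of intensity $\alpha$, with independent exponential marks of mean $1$, and define
\[\alpha_c=\inf\{\alpha:\P(\text{there is an infinite staircase})>0\}.\]
A point accepts $(u,v)$ with probability
\[\psi(u,v)=e^{-2u-2v}(3-e^{-u}-e^{-v}).\]
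As $\iint\psi=5/12$, the expected number of $k$-step staircases that start in a unit square is at most $C(5\alpha/12)^k$. Hence $\alpha_c\ge12/5$. For large $\alpha$, the unit squares containing a point with all marks above $3$ form a supercritical oriented percolation with steps $(1,2)$ and $(2,1)$. Hence $\alpha_c<\infty$.

\subsection{Below the critical intensity}

\begin{prop}\label{prop:sub}
If $\alpha<\alpha_c$, a staircase of extent at least $r$ starts in $[0,1]^2$ with probability at most $Ce^{-cr}$.
\end{prop}

\begin{proof}
By monotonicity we may assume $\alpha\ge1$. Under $\P_t$, let the intensity be $t$ and let the marks $b_j$ have mean $t$. After a vertical rescaling this is the original model with intensity $t^2$. Fix $t_0=\sqrt\alpha<t_1<\sqrt{\alpha_c}$, and let $t\in[t_0,t_1]$.

Let $a(x)$ and $b(x)$ be the largest $u$ and $v$ for which $x$ accepts $(u,0)$ and $(0,v)$. They are independent, and each is the maximum of two exponential variables, of rates $2$ and $2/t$ respectively. A staircase \df{issues from} a vertical segment $I$ if $x^0-(u_0,0)\in I$ for some $u_0>0$, and $x^0$ accepts $(u_0,v_1)$. Take $I=\{0\}\times[0,1]$.

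Let $S$ be a measurable set of marked points with bounded locations. An \df{exit} is a point $x\notin S$ of the process that ends a staircase issuing from $I$ whose other points are in $S$. Put
\[\varphi_t(S)=\E_t\sum_{\text{exits }x}(1+b(x)).\]
We claim that $\varphi_t(S)<1$ for some $t\in[t_0,t_1]$ and some $S$. Suppose not.

Restrict the process to $[0,2n]^2$. Let $E_n$ be the event that a staircase issuing from $I$ ends outside $[0,n]^2$, and let $\theta_n(t)=\P_t(E_n)$. Call a point \df{active} if it starts a staircase that ends outside $[0,n]^2$. The active points determine $E_n$. Let $v(z)\in[0,\infty]$ be the least value of $b$ that would make a point added at $z$ active. This is $0$ outside $[0,n]^2$, and depends only on the active points to the right of $z$. Set
\[S=\{x\text{ located in }[0,n]^2: b(x)<v(x)\}.\]
Adding points to a configuration of active points leaves the active set unchanged exactly when all added points are in $S$; to see this, consider the rightmost added point that is active. By the Mecke formula, given the active points, the other points therefore form a Poisson process on $S$ with the original intensity.

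Let $u(z)\in[0,\infty]$ be the least value of $a$ with which a point added at $z$ would end a staircase issuing from $I$. Define $u_S(z)\ge u(z)$ in the same way, using only points in $S$. On $E_n^c$, a point added at $z$ creates $E_n$ if and only if it accepts $(u(z),v(z))$. Differentiating the Poisson series term by term gives Russo's formula, in which $u$ and $v$ are held fixed:
\begin{align*}
\theta_n'(t)&=\E_t\Big[\mathbf 1_{E_n^c}\int_{[0,2n]^2}\frac{\partial}{\partial t}\big(t\,\psi(u(z),v(z)/t)\big)\,dz\Big]\\
&\ge\E_t\Big[\mathbf 1_{E_n^c}\int_{[0,2n]^2}(1+v(z)/t)\,e^{-2u_S(z)-2v(z)/t}\,dz\Big].
\end{align*}
Here we used $-\partial_v\psi\ge\psi\ge e^{-2u-2v}$, and the integrands are $0$ where an argument is infinite. On the other hand, for fixed active points, the Mecke formula gives
\[
\varphi_t(S)\le t\,\E_t\int_{[0,2n]^2}2e^{-2u_S(z)}\cdot2(1+v(z)+t/2)e^{-2v(z)/t}\,dz+Cn^2e^{-cn},
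\]
where the expectation is over a Poisson process on $S$. The last term bounds the contribution of single steps from $[0,n]^2$ to the outside of $[0,2n]^2$. As $\varphi_t(S)\ge1$, we obtain $\theta_n'\ge c(1-\theta_n)$ on $[t_0,t_1]$ for large $n$.

So with positive $\P_{t_1}$-probability infinitely many $E_n$ occur. The staircases issuing from $I$ form an almost surely locally finite tree, and thus one of them is then infinite. This contradicts $t_1^2<\alpha_c$ and proves the claim.

Fix $t$ and $S$ with $\varphi_t(S)<1$. By dominated convergence, for small $\epsilon>0$,
\[\gamma:=\E_t\sum_{\text{exits }x}(1+b(x))e^{\epsilon(\|x\|_1+b(x))}<1.\]
Let $\rho(r)$ be the probability that a staircase issuing from $I$ reaches $\{\|z\|_1\ge r\}$, and set $\rho(r)=1$ for $r\le0$. For $r$ above some $r_0$, such a staircase contains an exit $x$. Its remainder issues from one of at most $1+b(x)$ unit segments above $x$, and lies to the right of $x$. Whether $x$ is an exit depends only on $x$ and the points to its left. Hence
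\[\rho(r)\le\E_t\sum_{\text{exits }x}(1+b(x))\,\rho(r-\|x\|_1-b(x)),\qquad r>r_0.\]
Thus $m_R=\sup_{r\le R}e^{\epsilon r}\rho(r)$ satisfies $m_R\le\max(e^{\epsilon r_0},\gamma m_R)$, and so $\rho(r)\le Ce^{-\epsilon r}$. A staircase of extent at least $r$ starts in $[0,1]^2$ with probability at most $\E_t\sum_{x\in[0,1]^2}(1+b(x))\rho(r-b(x))\le Ce^{-\epsilon r}$. Rescaling and $t^2\ge\alpha$ finish the proof.
\end{proof}

\subsection{Above the critical intensity}

The \df{profile} of a staircase is the function given by $f(s)=x^l_2$ for $x^{l-1}_1<s\le x^l_1$.

\begin{prop}\label{prop:super}
Let $\alpha>\alpha_c$. There are $\delta\in(0,1)$, $h_1>0$ and $h_2\ge h_1+10\delta$ with the following property. Along some sequence $n\to\infty$, with probability tending to $1$, there is a staircase whose profile is defined on $[-n,n]$ and satisfies
\begin{equation}\label{eq:bend}
|f(-n)+h_1n|<\delta n,\qquad|f(0)|<\delta n,\qquad|f(n)-h_2n|<\delta n.
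\end{equation}
\end{prop}

\begin{proof}
Choose $\eta>0$ with $(1-\eta)\alpha>\alpha_c$, and first work at intensity $(1-\eta)\alpha$. Put $K=6\alpha$ and $\delta=\eta/(40K)$. Write $(U,V)$ for the total displacement of a finite staircase. Summing over the staircases that start in a unit square,
\[\E\sum e^{V-KU}\le3\alpha\sum_{k\ge0}\Big(\frac{3\alpha}{K+2}\Big)^k<\infty,\]
and likewise with $U$ and $V$ exchanged. So, with probability tending to $1$, every staircase starting in $[-n^2,n^2]^2$ has $V\le KU+\sqrt n$, $U\le KV+\sqrt n$, and a first step of size at most $\sqrt n$. By ergodicity, with probability tending to $1$ an infinite staircase starts in $[-n,0]^2$.

Fix $m$ with $(1-\eta/2)^{m-1}<1/(4K^2)$. On the above events, for large $n$, the profile of this infinite staircase satisfies $|f(0)|\le2Kn$ and
\[d_i:=\big(f(in)-f((i-1)n)\big)/n\in[1/(2K),2K],\qquad 1\le i\le m.\]
Hence $d_{i+1}\ge(1-\eta/2)d_i$ for some $i<m$. Then $(f(in)/n,d_i,d_{i+1})$ belongs to the compact set
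\[\{(y,g_1,g_2):|y|\le2K(m+1),\ g_1,g_2\in[1/(2K),2K],\ g_2\ge(1-\eta/2)g_1\}.\]
Take a finite $\delta/3$-net in this set. For each $i$ and each point of the net, consider the event that some profile takes values within $2\delta n/3$ of $(y-g_1)n$, $yn$, $(y+g_2)n$ at $(i-1)n$, $in$, $(i+1)n$. These are boundedly many increasing events, and the probability of their union tends to $1$. By the FKG inequality (the square-root trick), one of them has probability tending to $1$ along a subsequence. After a translation, this is \eqref{eq:bend} with $g_1,g_2$ in place of $h_1,h_2$.

Now multiply all negative second coordinates by $1-\eta$, keeping the marks. No step gets longer, so staircases are mapped to staircases. The image is a Poisson process of intensity at most $\alpha$, to which we may add points. We obtain \eqref{eq:bend} at intensity $\alpha$, with $h_1=(1-\eta)g_1$ and $h_2=g_2$. Finally, $h_2-h_1\ge\eta g_1/2\ge10\delta$.
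\end{proof}

\subsection{Staircases on the lattice}

To each $y\in B$ we associate a point at $py$, with marks
\[a_j=p\min\{k\ge3:y+(-k,j)\in A\},\qquad b_j=p\min\{k\ge3:y+(-j,k)\in A\}.\]
Staircases of these points are called \df{lattice staircases}.

If $q=\alpha p^2$, the marked points in any bounded square converge in distribution to those of the continuum model. Indeed, the locations converge to a Poisson process. With high probability no two of the corresponding $2$s are within $10$ rows, or within $10$ columns, of each other. Then any two of the half-lines defining the marks share at most one site, and with high probability no shared site is in $A$. So the marks converge to independent exponentials.

\begin{prop}\label{prop:lattice}
Let $q\le\alpha p^2$, where $\alpha<\alpha_c$. For small $p$, a lattice staircase of extent at least $r$ starts in a given unit square with probability at most $C\exp(-cr^{1/5})$.
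\end{prop}

\begin{proof}
Changing $0$s to $2$s preserves staircases, so assume $q=\alpha p^2$. For $r\ge1$, let $\pi(r)$ be the supremum, over squares of side $r$, of the probability that a staircase of extent at least $r$, with all steps of $\ell^1$-size at most $r$, starts in the square. This event depends only on the $3r$-neighborhood of the square.

A step between two given sites at $\ell^1$-distance $d$ requires two $2$s and at least $d-6$ given sites outside $A$. So a step larger than $r$ starts in a given square of side $60r$ with probability at most $Cr^2e^{-r/2}$. A staircase of extent at least $20r$ without such steps contains two pieces of extent at least $r$ whose starting points are at $\ell^1$-distance at least $17r$. Summing over the squares of side $r$ in which they start,
\[\pi(20r)\le60^4\pi(r)^2+Cr^2e^{-r/2}.\]
By Proposition~\ref{prop:sub} and the convergence above, we can fix an arbitrarily large $r_0$ such that $\pi(r_0)\le e^{-1}/(2\cdot60^4)$ for small $p$. Induction then gives $\pi(20^kr_0)\le e^{-2^k}/(2\cdot60^4)$. Apply this and the bound on large steps at the largest scale $20^kr_0\le r$.
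\end{proof}

\section{Preventing the spread of $1$s when $q$ is large}\label{sec:block}

In this section we consider the standard variant, with $q\ge\alpha p^2$ for a fixed $\alpha>\alpha_c$.

\subsection{Defining a protected region}

Let $Y$ be the set of all initial $1$s, and let $\bar A=Y^{(200)}$. By Lemma~\ref{lem:rect}, a site is in $\bar A\setminus A$ with probability $O(p^2)$, and fails to be calm with probability $O(p^{100})$. A set $U$ is \df{sound} at $x\in U$ if:
\begin{itemize}
\item[(P1)] $x\notin\bar A$, or $x$ is at $\ell^1$-distance more than $2$ from $U^c$; and
\item[(P2)] $x\in B$, or $x$ has at most one neighbor outside $U\cup B$.
\end{itemize}
Every superset of $U$ is then also sound at $x$. A set is \df{protected} if it is sound at all of its sites.

\begin{lemma}\label{lem:protect}
If $U$ is protected and all its sites are calm, no site of $U\setminus\bar A$ is ever in state $1$. This holds for both the two-stage and the polluted dynamics.
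\end{lemma}

\begin{proof}
Let $x$ be such a site that enters state $1$ at the earliest time. Then $x\notin B$, and $x$ has two neighbors in $(U^c\setminus B)\cup(U\cap\bar A)$. By (P2) they are not both in the first set. By Lemma~\ref{lem:rect} they are not both in the second. One in each contradicts (P1).
\end{proof}

Soundness is increasing in the configuration for the order $1\prec0\prec2$. To construct $U$ we may therefore assume $q=\alpha p^2$.

\subsection{Constructing a protected region}

Take $\delta,h_1,h_2$ from Proposition~\ref{prop:super}, and let $n$ be an integer. A \df{bend} at the origin is a nondecreasing function $f:[-n,n]\cap\Z\to\Z$ such that:
\begin{itemize}
\item[(B1)] the inequalities \eqref{eq:bend} hold, even if the arguments of $f$ are changed by at most $4$ within $[-n,n]$; and
\item[(B2)] $U_f=\{(s,y):|s|\le n,\ y\ge f(s)\}$ is sound at each of its sites with $|s|\le n-2$.
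\end{itemize}
Bends at other sites are defined by translation. The existence of a bend at $w$ depends only on sites within distance $Cn$ of $w$, where $C$ is independent of $n$.

\begin{lemma}\label{lem:bend}
For every $\epsilon>0$ there is $\nu>0$ such that, for $n=\lfloor\nu/p\rfloor$ and small $p$, a bend at the origin exists with probability at least $1-\epsilon$.
\end{lemma}

\begin{proof}
Choose $\nu$, and then $R$, so that with probability above $1-\epsilon/2$ a continuum staircase in $[-R,R]^2$ satisfies \eqref{eq:bend} at scale $\nu$. Almost surely its defining inequalities are strict, and no point has first coordinate $0$ or $\pm\nu$. So the same holds for a lattice staircase, through sites $y^0,\ldots,y^k$, with room to spare.

Consider the $2$s in $[-R/p,R/p]^2$. By first moment bounds, the following holds with high probability. No two of them are within $10$ rows or within $10$ columns of each other. No site of $\bar A\setminus A$ in $[-2R/p,2R/p]^2$ is within $5$ rows or within $5$ columns of one of them. No $1$ is within distance $5$ of a site $(y_1,y'_2)$, where $y,y'$ are among them, possibly equal.

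If $y^l$ uses option $(i,j)$ in \eqref{eq:accept}, put $c^l=y^l+(-j,i)$. Let $f(s)=c^l_2$ for $c^{l-1}_1<s\le c^l_1$. Then (B1) holds. Condition (P2) needs checking only at the corners $c^l$, and holds because $y^l$ is $c^l$ or its south or east neighbor. The sites relevant to (P1) form two rows along each horizontal piece of the graph of $f$, and two columns along each vertical piece. By \eqref{eq:accept} these contain no site of $A$, except possibly within distance $5$ of some $(y_1,y_2')$. The previous paragraph excludes these exceptions, as well as the sites of $\bar A\setminus A$.
\end{proof}

\begin{prop}\label{prop:shell}
With high probability the origin lies in a protected set of diameter $O(p^{-37})$.
\end{prop}

\begin{proof}
Let $\omega=\lfloor(h_1+5\delta)n\rfloor$ and $\sigma=\lfloor\delta n\rfloor$, so that $(h_1+3\delta)n\le\omega\pm\sigma\le(h_2-3\delta)n$. Let $f$ be a bend at $w$, and let $g$ be a bend at $w+(n,\omega\pm\sigma)$. By (B1), the first two columns of $U_g$ lie in $U_f$, and the last two columns of $U_f$ lie in $U_g$. So, along a sequence of bends with such steps, the union of the sets $U_f$ is sound except in its first two and last two columns.

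Let $J=\lceil1/p\rceil$, and let $L\in[p^{-2},p^{-37}]$ be even. For $i+j$ even, call $(i,j)$ open if there is a bend at $(in,(i-L)\omega+j\sigma)$. With steps $(1,\pm1)$, this is an oriented percolation whose range of dependence does not depend on $\epsilon$. For small $\epsilon$, with probability at least $1/2$ an open path joins $(0,0)$ to $(L,0)$ within $|j|\le J$. Indeed, a blocking contour of length $l<J$ lies within distance $Cl$ of an endpoint, so the failure probability is at most
\[\sum_{l\ge1}Cl^2(C\epsilon^c)^l+CLJ\sum_{l\ge J}(C\epsilon^c)^l.\]

Given such a path, let $V$ be the intersection of the union of its sets $U_f$ with the closed southeast quadrant. By (B1) and the monotonicity of bends,
\begin{equation}\label{eq:axes}
V\supset\big([0,4]\times[-L\omega+n,0]\big)\cup\big([0,(L-1)n]\times[-4,0]\big).
\end{equation}
Also, $V$ has no site to the right of column $(L+1)n-2$, and no site below row $-L\omega-n$ in columns $0,1,2$.

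Require the mirror images of this event in the other three quadrants. Require also a \df{fortress} at each of $(\pm Ln,0)$ and $(0,\pm L\omega)$. This is a square of radius $2n$ centered there, with its corners in $B$ and no site of $\bar A$ in its two outer layers. A fortress is protected, and has probability at least $q^4(1-2p)^{32n}\ge cq^4$ by the FKG inequality. By the same inequality, all eight events occur with probability at least $cq^{16}\ge p^{33}$.

Let $U$ be the union of the four sets $V$ and the four fortresses. It is sound in the fortresses, and at all its sites farther than $2$ from both axes. By \eqref{eq:axes} and the sentence after it, each remaining site has its whole $2$-neighborhood in $U$. So $U$ is protected, and it contains the origin.

The eight events depend only on the sites $(s,y)$ with $\big||s|/n+|y|/\omega-L\big|\le CJ$. The choices $L=2k\lceil p^{-2}\rceil$, $1\le k\le p^{-34}$, therefore give independent trials, and with high probability one succeeds.
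\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:poll} when $\liminf q/p^2>\alpha_c$]
With high probability the origin is not in $\bar A\cup B$, and all sites within distance $p^{-38}$ of it are calm. Apply Proposition~\ref{prop:shell} and Lemma~\ref{lem:protect}.
\end{proof}

\section{Eliminating $0$s below the threshold}\label{sec:elim}

Put $\ell=\log(1/p)$. From now on we assume $q\le\alpha p^2$ with a fixed $\alpha<\alpha_c$ in the standard variant, and $q\le c_0p^2/\ell$ in the modified one. In both cases $1/p\le Cq^{-1/2}$. Our scales are
\[
D=\lceil q^{-0.51}\rceil,\quad H=\lceil q^{-0.6}\rceil,\quad N=\lceil q^{-1.01}\rceil,\quad\tau=100ND,\quad M=\lceil\exp(q^{-0.55})\rceil,\quad T=M^2.
\]
An \df{obstacle} is a $B$-spanned rectangle with longest side at most $H$, and $O=B^{(H)}$ is the union of the obstacles. Calmness now refers to $B$ and $H$. By Lemma~\ref{lem:rect}, a site fails to be calm with probability at most $e^{-H}$. By the same lemma and induction on $t$,
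\begin{equation}\label{eq:calm}
\text{if $x\notin O$ and all sites within distance $t$ of $x$ are calm, then $\xi_t(x)\ne2$.}
\end{equation}

\subsection{Blocks and $q$-boxes}

A \df{block} is any square $\Lambda$ of $10D\times10D$ sites. A set $X$ is \df{stable} in $\Lambda$ if $(A\cap\Lambda)\setminus O\subset X\subset\Lambda\setminus O$, and no site of $\Lambda\setminus(X\cup O)$ has the neighbors in $X$ that (D0) requires. A set is \df{long} if it is $*$-connected and has diameter at least $2D$.

A horizontal (vertical) \df{alignment} of $\Lambda$ is a pair of initial $2$s, both within distance $2$ of $\Lambda$, whose rows (columns) differ by at most $10$. One pair may give an alignment of each type.

The \df{$q$-boxes} are $Q_z=Nz+[0,N)^2$, $z\in\Z^2$. A \df{chain} is a sequence of $q$-boxes whose indices form a self-avoiding path. Let $Q^+$ be the $10D$-neighborhood of $Q$. A $q$-box $Q$ is \df{good} if:
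\begin{itemize}
\item[(G1)] every obstacle $R$ that meets $Q^+$ has $k(R)\le2$;
\item[(G2)] in every block in $Q^+$, any three alignments have the same type and form a triangle;
\item[(G3)] if $X$ is stable in a block $\Lambda\subset Q^+$ and contains a long set, then all connected components of $\Lambda\setminus X$ have diameter less than $2D$; and
\item[(G4)] every horizontal or vertical interval of $\lfloor N/2\rfloor$ sites in $Q$ meets $B$.
\end{itemize}
Goodness is determined by $A$ and $B$ within distance $2H$ of $Q$.

\begin{prop}\label{prop:good}
If $c_0$ is small enough, a $q$-box is good with high probability.
\end{prop}

Three of the conditions are easy. Condition (G1) fails with probability $O(N^2q^3)$, and (G4) with probability at most $2N^2e^{-qN/3}$. If three alignments on $m\le6$ sites violate (G2), those of each type form a forest, so they restrict three coordinates to boundedly many values. The expected number of such configurations is at most $CN^2D^{2m-5}q^m=O(q^{0.41})$. We verify (G3) in the next subsection.

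Here are some consequences of (G1) and (G2) for a block $\Lambda\subset Q^+$. At most four $2$s take part in alignments; we call the other initial $2$s in $\Lambda$ \df{regular}. No three $2$s are pairwise within distance $10$. Every site of $(O\setminus B)\cap\Lambda$ is a common neighbor of two initial $2$s. There is at most one such pair, and so there are at most two such sites. In particular, some row of $\Lambda$ has at most one site of $O$, so $\Lambda\setminus O$ contains an interval of $2D+1$ sites.

\subsection{Contours}

Assume (G1) and (G2), and let $X$ be stable in a block $\Lambda\subset Q^+$. In the modified variant let $U=\Lambda\setminus X$. In the standard variant, obtain $U$ from $\Lambda\setminus X$ by deleting every regular $2$ with at least three neighbors in $X$. In both cases $|U\cap A|\le2$.

Orient the dual edges between $U$ and $\Lambda\setminus U$ so that $U$ is on the left. Where four of them meet, turn left. This divides the edges into \df{contours}, each closed or with both ends on the boundary of $\Lambda$. After rounding the corners, they are disjoint simple curves. A \df{segment} is a maximal straight piece of a contour.

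\begin{lemma}\label{lem:top}
If $X$ violates (G3), then some contour has length at least $D$.
\end{lemma}

\begin{proof}
Interior sites of a self-avoiding path in $\Lambda\setminus X$ are not deleted, so $U$ contains a connected set of diameter at least $2D-2$. No contour crosses this set or the long subset of $X$. A path between the two sets crosses some contour an odd number of times, and that contour separates them. Suppose it has length less than $D$. Then the part of the block outside its bounding rectangle is connected, so one of the two sets lies in this rectangle. This is impossible.
\end{proof}

Every left turn goes around a site $x\in U$ with two perpendicular neighbors in $\Lambda\setminus U$. There are three cases.
\begin{itemize}
\item The site $x$ is a regular $2$. We say that $x$ \df{owns} the turn. In the standard variant $x$ has exactly two neighbors in $\Lambda\setminus U$, and so owns one turn. In the modified variant, on a contour of length more than $4$, it owns either one turn or two consecutive ones.
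\item The site $x$ is not in $O$. By stability this happens only in the standard variant. Then $x$ has exactly one neighbor in $X$ and exactly one deleted neighbor $y$. We say that $y$ owns the turn. It owns no other, since $x$ is its only neighbor in $U$.
\item The site $x$ is one of the at most six other sites of $O\cap\Lambda$. Such turns are \df{irregular}, and there are at most $24$ of them.
\end{itemize}
If both ends of a segment are owned, they have the same owner, since two different owners would be aligned.

The total turning of a simple closed curve is $\pm2\pi$. Closing a contour along the boundary of $\Lambda$ if necessary, we see that it has at most four more right turns than left turns. Write $\#LL$ and $\#RR$ for the numbers of its segments that join two left turns and two right turns. As runs of left and right turns alternate, we also have
\begin{equation}\label{eq:turn}
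\#RR\le\#LL+4,\qquad\text{and}\qquad\#RR=\#LL-4\ \text{ if the contour is closed and counterclockwise.}
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:good} for the standard variant]
With high probability every interval of $\lceil q^{-0.505}\rceil$ sites in $Q^+$ has at least three sites of $A$. Then all segments have length $o(D)$. A segment joining two left turns has an irregular end. By \eqref{eq:turn}, all but boundedly many segments of a contour therefore join an owned left turn to a right turn. So a contour of length at least $D$ has a stretch of length at least $cD$ on which owned left turns alternate with right turns.

Rotate so that this stretch moves east and north. Let its left turns be at the sites $c^0,\ldots,c^k$. The owner of the turn at $c^l$ is $y^l=c^l+(j,-i)$, for one of the options $(i,j)$ in \eqref{eq:accept}. The owners are distinct and regular, so both of their coordinates increase by more than $10$ at each step.

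Let $0<l<k$, and consider a site $x=c^l-(s,0)$ with $2\le s<c^l_1-c^{l-1}_1$. This site and its two vertical neighbors are in $\Lambda$. They are not in $O$, because $y^l$ is regular. Thus $x\notin X$, while its south neighbor is in $X$. By stability its north neighbor is not in $X$. So neither $x$ nor its north neighbor is in $A$, and the marks of $y^l$ satisfy $\min(a_i,a_{i+1})\ge p(y^l_1-y^{l-1}_1)$. In the same way, $\min(b_j,b_{j+1})\ge p(y^{l+1}_2-y^l_2)$.

Hence $y^1,\ldots,y^{k-1}$ form a lattice staircase of extent at least $cpD\ge cq^{-0.01}$. By Proposition~\ref{prop:lattice}, such a staircase exists in $Q^+$, in any of the four orientations, with probability at most $CN^2\exp(-cq^{-0.002})\to0$. Lemma~\ref{lem:top} now gives (G3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good} for the modified variant]
Call a segment \df{pinned} if one of its ends is an owned turn, and \df{free} otherwise. Consider a contour of length more than $4$, with $n$ owners and $m$ segments, of which $k$ are free. It has at most $2n+24$ left turns, and $\#LL\le n+48$. By \eqref{eq:turn} and the bound on right turns,
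\begin{equation}\label{eq:count}
m\le4n+C,\qquad k\le n+C.
\end{equation}

Partition the dual vertices into square cells of side $\beta=\lceil1/p\rceil$. Let $j_i$ be the distance between the indices of the cells that contain the two ends of segment $i$. Put $J=\sum_i(j_i+1)$, so the contour has length at most $\beta J$. Call segment $i$ \df{located} if it is pinned or $j_i>32\ell$. The \df{record} of the contour consists of:
\begin{itemize}
\item its initial cell, whether it is closed, and the direction and value $j_i$ of each segment;
\item which turns are owned, their exact positions, and their owners; and
\item the line on which each located free segment lies.
\end{itemize}

The record determines at least $(j_i-1)\beta$ edges of each located segment. Let $S$ be the set of sites to the left of these edges. A site borders four edges, so $|S|\ge\frac\beta4\sum_{\text{located}}(j_i-1)$. For the record to occur, its $n$ owners must be in $B$, and $|S\cap A|\le2$. The density of $A$ is at least $p/2$, and $\mathbf 1\{|S\cap A|\le2\}\le4\cdot2^{-|S\cap A|}$. So the record occurs with probability at most
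\[W=4(2q)^n\exp\Big(-\frac1{16}\sum_{\text{located}}(j_i-1)\Big).\]

Fix $m,n,k$ and the initial cell. The directions, the choice of owned turns, and the choice of consecutive turns that share an owner give at most $C^m$ possibilities. Given these and the $j_i$, there are at most $(C\beta^2)^n$ choices for the owners and their turns, and at most $\beta$ choices for each recorded line. In the sum of $We^{J/\ell}$ over the $j_i$, a pinned segment contributes $\sum_{j\ge0}e^{-(j-1)/16+(j+1)/\ell}\le C$. A free segment contributes
\[\sum_{j\le32\ell}e^{(j+1)/\ell}+\beta\sum_{j>32\ell}e^{-(j-1)/16+(j+1)/\ell}\le C\ell.\]
Therefore, summing over the records with these $m,n,k$ and this initial cell,
\begin{equation}\label{eq:records}
\sum We^{J/\ell}\le C^m(q/p^2)^n\ell^k.
\end{equation}
By \eqref{eq:count}, the sum of the right side over $m,n,k$ is at most $\ell^C\sum_n(Cq\ell/p^2)^n$. This is at most $2\ell^C$ if $c_0$ is small. A contour of length at least $D$ has $J\ge D/\beta\ge cq^{-0.01}$. So the probability that (G1) and (G2) hold and such a contour occurs is at most $CN^2\ell^C\exp(-cq^{-0.01}/\ell)\to0$. Apply Lemma~\ref{lem:top}.
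\end{proof}

We next deal with the small holes allowed by (G3).

\begin{lemma}\label{lem:holes}
Let $Q$ be good, let $x\notin O$ be within distance $1$ of $Q$, and let $\Lambda$ be a block centered at $x$. In the standard variant, every stable set $X$ in $\Lambda$ that contains a long set also contains $x$. In the modified variant, this conclusion holds with high probability for $Q=Q_0$ and $x=0$.
\end{lemma}

\begin{proof}
Consider the standard variant, and suppose $x\notin X$. Let $Z$ be the component of $x$ in $\Lambda\setminus(X\cup O)$. By (G3) it is far from the boundary of $\Lambda$. Each of its sites has at most one neighbor in $X$. Consider the two ends, possibly equal, of a maximal interval in the top row of $Z$. They have two distinct neighbors in $O$ that lie in this row or the one above it. Call these the top witnesses, and define witnesses for the other three sides in the same way.

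The top witnesses yield two initial $2$s within distance $2$ of the top row of $Z$, and these form a horizontal alignment. The other sides yield alignments as well. Both types occur, so by (G2) there is exactly one alignment of each type. Hence the top and bottom rows of $Z$ differ by at most $4$, and so do its extreme columns. It follows that there are exactly two initial $2$s, say $a$ and $b$, within distance $2$ of $Z$.

If $\|a-b\|_1\le2$, the smallest rectangle containing $a$ and $b$ is an obstacle. It contains all the witnesses, and hence contains $Z$, a contradiction. Otherwise the witnesses on every side are $a$ and $b$. Both are then weakly above the top row of $Z$ and weakly below its bottom row, so they are in the same row. Likewise they are in the same column, again a contradiction.

Now consider the modified variant. With high probability $Q_0$ is good, $0\notin O$, and $\Lambda$ has no alignment, since $q^2D^3\to0$. Suppose $0\notin X$. The component of $0$ in $U$ is not a single site, by stability, and is far from the boundary of $\Lambda$, by (G3). Its outer contour is counterclockwise and has no irregular turns. So \eqref{eq:turn} gives $k=\#RR\le n-4$. The contour surrounds the origin, so $J\ge\|z\|_\infty-1$, where $z$ is the index of its initial cell. By \eqref{eq:records}, such a contour has probability at most
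\[C\sum_{z\in\Z^2}e^{-\|z\|_\infty/\ell}\;\ell^{-4}\sum_n(Cq\ell/p^2)^n=O(\ell^{-2}).\qedhere\]
\end{proof}

\subsection{Spreading the $1$s}

A $q$-box $Q$ is \df{lit} at time $t$ if the $1$s in $Q^+\setminus O$ at that time contain a long set.

\begin{lemma}\label{lem:fill}
Suppose that $Q$ is good and lit at time $t$, and that $Q^+\setminus O$ has no $2$s at time $t+\tau$. Then at time $t+\tau$ every block in $Q^+$ has a stable set that consists of $1$s and contains a long set. In particular, the four adjacent $q$-boxes are lit. In the standard variant, $Q$ has no $0$s at time $t+\tau+1$.
\end{lemma}

\begin{proof}
At time $t$, the $1$s in $\Lambda\setminus O$ contain a long set for some block $\Lambda\subset Q^+$. Within $100D^2$ steps, the smallest stable set containing these $1$s consists of $1$s. By (G3) and planar duality, it contains a $*$-crossing of every $5D\times5D$ square in $\Lambda$. We can therefore repeat the argument in any block that shares such a square with $\Lambda$. After $N/D$ rounds all blocks in $Q^+$ have been treated.

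In the standard variant, Lemma~\ref{lem:holes} shows that all sites outside $O$ within distance $1$ of $Q$ are now $1$s. By (G1) and (G2), every site of $Q\cap(O\setminus B)$ has two neighbors outside $O$. So it is not a $0$ one step later.
\end{proof}

A $q$-box is \df{reached} if all sites within distance $2T$ of it are calm, and it starts a chain of at most $M$ good boxes, the last of which is lit at time $0$. This depends only on sites within distance $3T$ of the box. Since $M\tau+1\le T$, \eqref{eq:calm} lets us apply Lemma~\ref{lem:fill} along the chain. Thus the conclusions of that lemma hold for a reached box at some time before $T$.

\begin{lemma}\label{lem:reach}
The probability that a given $q$-box starts a chain of $M$ good boxes but is not reached is at most $T^{-10}$. With high probability, a chain of reached boxes joins $Q_0$ to some $Q_z$ with $\|z\|_\infty=T^3$.
\end{lemma}

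\begin{proof}
Condition on $A$ and $B$. Choose a chain of $M$ good boxes, and in each box an interval of $2D+1$ sites outside $O$. Because of the secondary $1$s, these intervals consist of $1$s independently, each with probability at least $p^{2(2D+1)}\ge M^{-1/2}$. So the first probability is at most $e^{-\sqrt M}+CT^2e^{-H}\le T^{-10}$. By Proposition~\ref{prop:good} and \cite{LSS}, with high probability $Q_0$ starts an infinite chain of good boxes. A union bound over $O(T^6)$ boxes gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mod} and the rest of Theorem~\ref{thm:poll}]
With high probability $Q_0$ is reached and $0\notin O$. By Lemmas~\ref{lem:fill} and~\ref{lem:holes}, with high probability the origin enters state $1$ by time $T$. The only property of the growth of $2$s that we used is \eqref{eq:calm}, which also holds in the polluted model. This proves Theorem~\ref{thm:poll}. For Theorem~\ref{thm:mod} we add \cite[Theorem 1.3]{FGS}: in the modified variant, the probability that the origin is ever in state $2$ tends to $0$ as $(p,q)\to(0,0)$.
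\end{proof}

\section{Occupation by $2$s in the standard variant}\label{sec:occ}

We keep the notation of Section~\ref{sec:elim}, consider the standard variant, and put $\lambda=\pi^2/18$. Let $\mathcal I_z$ be the event that at time $T^4$ there is a chain of $2T^3$ boxes, entirely in state $2$, that starts with $Q_{z+(0,1)}$ and ends with a box whose second index is $z_2+T^3$. This event depends only on sites within distance $3T^4$ of $Q_z$.

\begin{prop}\label{prop:ignite}
We have $\P(\mathcal I_0)\ge\exp(-(2\lambda+o(1))/q)$.
\end{prop}

We prove this using the next two lemmas.

\subsection{$2$-ignition}

Shift coordinates so that $Q_0$ is $\Delta=[1,N]^2$. Put
\[s=\lceil q^{-0.9}\rceil,\qquad r=5s,\qquad n=r(\lfloor N/r\rfloor-3),\qquad c_y=r+s(1+(y\bmod4)).\]
Enlarge the square $(r,2r]\times(2r,3r]$ to $(r,r+n]\times(2r,2r+n]$ by alternately adjoining a batch of $r$ columns on the right and a batch of $r$ rows on top. Call the adjoined columns and rows \df{lines}, and let $\Sigma$ be their union. The \df{seed} is $(r,2r]\times\{r\}$. Let $x^*=(c_N,N+1)$ and $\Delta^*=\Delta\cup\{x^*\}$.

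Let $P$ be the set of initial $2$s in $\Delta$ outside the seed. A configuration on $\Delta^*$ is a \df{droplet} if:
\begin{itemize}
\item[(I1)] the $2$s in $\Delta\setminus\Sigma$ are exactly the seed and the sites $(c_y,y)$ with $y\in(r,3r]\cup(2r+n,N]$;
\item[(I2)] in each batch, the last line contains a $2$, and so does at least one of any two consecutive lines;
\item[(I3)] two sites of $P$ whose rows differ by at most $3$ have columns that differ by at least $2D$; and
\item[(I4)] $x^*$ and all sites of $([1,3r]\times(r,r+10])\setminus P$ are $1$s, and every horizontal or vertical interval of $D$ sites in $\Delta$ without a $2$ contains a $1$.
\end{itemize}

\begin{lemma}\label{lem:cost}
A droplet has probability at least $\exp(-(2\lambda+o(1))/q)$.
\end{lemma}

\begin{proof}
Condition (I1) has probability at least $q^{5r}(1-q)^{9Nr}=e^{-o(1/q)}$. By \cite[Proposition 5 and Lemma 8]{Hol}, there is a positive decreasing function $g$ with $\int_0^\infty g=\lambda$ such that a batch whose lines have length at least $jr$ satisfies (I2) with probability at least $qe^{-rg(jrq)}$. So (I2) has probability at least $q^{2N/r}e^{-2\lambda/q}$. (If (D1) requires perpendicular neighbors, we ask for a $2$ in every line. Then $g(z)=-\log(1-e^{-z})$ and $\lambda=\pi^2/6$.)

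For (I3), condition on which lines contain a $2$, and reveal these lines in the order in which they were adjoined. Put $K=q^{-0.1}$. We ask that each has at most $K$ sites in state $2$, has none within $2D$ of its ends, and creates no violation of (I3). The second requirement keeps the $2$s of earlier perpendicular lines far from the current line. So, if the earlier lines complied, at most $CDK$ sites of the current line are forbidden. If this line has $m\in[r,N]$ sites, it fails with conditional probability at most
\[\frac{CDKq+CmDq^2+mq/K}{\frac12\min(1,mq)}\le Cq^{0.09}.\]
There are at most $2N$ lines, and $(1-Cq^{0.09})^{2N}=e^{-o(1/q)}$. Finally, given the $2$s, (I4) has probability at least $p^{30r+1}(1-2N^2e^{-pD})=e^{-o(1/q)}$.
\end{proof}

\begin{lemma}\label{lem:env}
With high probability the following hold.
\begin{itemize}
\item[(E1)] All sites within distance $3T^4$ of $\Delta$ are calm. The set $O$ contains no corner of $\Delta$, and no site within distance $2$ of $(c_{N-1},N-1)$ or $(c_N,N)$.
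\item[(E2)] There is an infinite chain of good boxes $Q^1=Q_{(0,1)},Q^2,\ldots$ in which $Q^i$ has second index $\lceil i/2\rceil$.
\item[(E3)] For $d\ge N$, there is no path of at most $\min(dq^{-0.6},T^4)$ steps from row $N+d$ to $\Delta$ in which every downward step that starts above row $N$ starts at a neighbor of $O$.
\end{itemize}
\end{lemma}

\begin{proof}
A union bound gives (E1). For (E2), call $z$ open if $Q_z$ and its two horizontal neighbors are good. Then use Proposition~\ref{prop:good}, \cite{LSS}, and oriented percolation with steps $(\pm1,1)$.

Assume (E1), and consider a path that violates (E3). Put $t=dq^{-0.6}$ and $i_1=N+d$. Given $i_j>N$, let $x_j$ be the start of the first downward step from row $i_j$. Let $R_j$ be a maximal obstacle containing a neighbor of $x_j$, and put $i_{j+1}=i_j-3k(R_j)$. Stop when $i_{j+1}\le N$.

The rectangle $R_j$ has fewer than $2k(R_j)$ rows, so the $R_j$ are distinct. By Lemma~\ref{lem:rect} they are disjoint, and disjoint rectangles are spanned independently. We have $\sum3k(R_j)\ge d$, and the horizontal displacements $u_j$ between consecutive $x_j$ satisfy $\sum|u_j|\le t$. With $\theta=q^{0.7}$, multiply the probability of each such sequence by
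\[\exp\Big(\theta\big(t-\textstyle\sum|u_j|\big)+\sum3k(R_j)-d\Big)\ge1.\]
There are at most $3t$ choices of $x_1$. Summing over all sequences bounds the probability by
\[3t\,e^{\theta t-d}\sum_{m\ge1}\Big(\frac3\theta\sum_{k=1}^HCk^3(e^4kq)^k\Big)^m\le e^{-d/2},\]
since the expression in parentheses is $O(q^{0.3})$. Now sum over $d\ge N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ignite}]
Sample a background configuration, to which $O$, calmness and goodness refer. Obtain $\xi_0$ by resampling $\Delta^*$ independently. It suffices to show that $\mathcal I_0$ occurs if the background satisfies (E1)--(E3) and the new configuration on $\Delta^*$ is a droplet. We may set all sites farther than $3T^4$ from $\Delta$ to $0$. They then remain $0$, and we ignore them.

\emph{Step 1: backward paths.} Let $G=P\cup(O\setminus\Delta)$. A site $x\notin G$ has at most one neighbor in $G$. Indeed, (I3) excludes two neighbors in $P$, and (E1) excludes one in $P$ and one in $O\setminus\Delta$. Two neighbors in $O\setminus\Delta$ would force $x\in O\cap\Delta$ by Lemma~\ref{lem:rect}. Then $x$ would be a corner of $\Delta$, contrary to (E1).

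So a site outside $G$ and the seed that is a $2$ at time $t$ has a neighbor outside $G$ that is a $2$ at time $t-1$. Step to such a neighbor, going down only when there is no other choice. Iterating gives a path of at most $t$ steps to the seed. Each of its downward steps starts at a site whose west, east or north neighbor is in $G$.

\emph{Step 2: the fuse is slow.} Let $F=(r,2r]\times[r,r+s]$, and let $t^*$ be the first time a $2$ appears outside $G\cup F$. Such a $2$ has one neighbor in $F$ and one in $G\setminus F$, so by (I1) it is in row $r+s+1$.

Consider any $2$ outside $G$ at a time $t\le t^*$, in a row $r+y$ with $y\ge10$. After its first site, its backward path stays in $F$. The first downward steps from the rows $r+y,r+y-2,\ldots$ start next to sites of the form $(c_i,i)$. For two consecutive such steps the values of $i$ differ by $1$, $2$ or $3$, so the values of $c_i$ differ by at least $s$. Hence
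\begin{equation}\label{eq:fuse}
t\ge(y/2-1)(s-2)>ys/4.
\end{equation}
In particular $t^*>s^2/4$, and $s^2\gg\tau$.

\emph{Step 3: the $1$s sweep the droplet.} Let $W$ be $[1,3r]$ or $[1,N]$, and let $r<y<N$. Suppose that $(W\times\{y\})\setminus P$ consists of $1$s at time $t$, and that $(W\times\{y,y+1\})\setminus P$ has no $2$s at time $t+D$. Then $(W\times\{y+1\})\setminus P$ consists of $1$s at time $t+D$. To see this, remove from row $y+1$ the sites in $P$ or directly above $P$. By (I3), the remaining intervals have at least $D$ sites each. By (I4), they are filled within $D-1$ steps. Each site directly above $P$ then has two horizontal neighbors in state $1$.

Apply this with $W=[1,3r]$, starting from row $r+10$ at time $10D$. Row $r+y$ is filled by time $yD$ for all $y\le r$; the $2$s do not interfere, by \eqref{eq:fuse}. Next the $1$s advance to the right through $(3r,N]\times(2r-D,2r]$, taking at most $D$ steps per column. Then apply the claim with $W=[1,N]$, from row $2r$ to row $N$. We conclude that $([1,N]\times[2r,N])\setminus P$ consists of $1$s throughout the time interval $[\tau,s^2/4]$. Also, $(r,2r]\times[r,2r]$ has no $0$s at time $\tau$.

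\emph{Step 4: the $1$s stay ahead.} We show by induction on $i\le2T^3$ that Lemma~\ref{lem:fill} applies to $Q^i$ with $t=i\tau$. During $[\tau,s^2/4]$, every site of $\Delta^*$ above row $2r$ that has a neighbor outside $\Delta^*$ is a $1$. For the evolution outside $\Delta^*$ in this period, we may therefore count all sites of $\Delta^*$ above row $2r$ as $1$s. With this convention $Q^1$ is lit, and the proof of Lemma~\ref{lem:fill} applies to $Q^1$ and $Q^2$ despite the resampling. For $i\ge3$, the set $(Q^i)^+$ does not meet $\Delta^*$.

It remains to check that $(Q^i)^+\setminus(O\cup\Delta^*)$ has no $2$s at time $(i+1)\tau$. For $i\le10$ this follows from Step 2. For $i>10$, a site of $(Q^i)^+$ is in a row $N+d$ with $d\ge iN/4$. We have $(i+1)\tau\le800dD\le dq^{-0.6}$ and $(i+1)\tau\le T^4$, so a backward path from this site would contradict (E3). Thus $Q^1,\ldots,Q^{2T^3}$ have no $0$s at time $3T^3\tau$.

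\emph{Step 5: the $2$s spread.} In a region without $0$s, the $2$s perform ordinary bootstrap percolation. By (I1) and (I2) they fill $(r,2r]\times[r,3r]$, then $\Sigma$, and then the rest of $(r,r+n]\times(2r,N]$. This takes at most $N^2$ steps. Since $n\ge N/2$, condition (G4) lets them fill $Q^1,Q^2,\ldots$ in turn, in at most $N^2$ steps each. All of this is complete by time $T^4$.
\end{proof}

\subsection{Reaching the origin}

\begin{proof}[Proof of Theorem~\ref{thm:time} and the rest of Theorem~\ref{thm:main}]
The $2$s are dominated by ordinary bootstrap percolation started from $B$. So Holroyd's theorem, quoted in the introduction \cite[Theorems 3 and 4]{Hol}, gives $\P(q\log T_2\ge\lambda-\epsilon)\to1$ for every $\epsilon>0$.

For the upper bound let $L=\lceil\exp((\lambda+\epsilon)/q)\rceil$, and note that $T=e^{o(1/q)}$. The events $\mathcal I_z$, $z\in[0,L]^2\cap T^4\Z^2$, are independent. By Proposition~\ref{prop:ignite}, with high probability one of them occurs, say at $z^*$.

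Call $w\in\Z^2$ \df{successful} if there is a circuit of reached boxes around the annulus $\{z:T\le\|z-Tw\|_\infty\le2T\}$. These events have bounded range of dependence. By Proposition~\ref{prop:good}, \cite{LSS} and Lemma~\ref{lem:reach}, their probability tends to $1$. A $*$-path of indices of unreached boxes with diameter at least $T^2$ yields a self-avoiding $*$-path of at least $T/2$ unsuccessful points. So such a path exists in $[-2L,2L]^2$ with probability at most $CL^2e^{-T}\to0$.

If there is no such path, then every rectangle of indices in $[-2L,2L]^2$ with sides at least $2T^2$ is crossed in both directions by chains of reached boxes. We obtain circuits in the annuli with radii $2T^2$ and $4T^2$ around $0$ and around $z^*$. We also obtain crossings of $[-2L,2L]^2$ within a horizontal strip centered at $0$ and within a vertical strip centered at $z^*$, both of width $2T^2$. These circuits and crossings form a connected set. This set meets the chain from Lemma~\ref{lem:reach}, and also the chain given by $\mathcal I_{z^*}$.

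Hence a chain of at most $LT^7$ reached boxes joins $Q_0$ to a box that is entirely in state $2$ at time $T^4$. Reached boxes have no $0$s after time $T$, and they satisfy (G4). So the $2$s move along this chain in at most $N^2$ steps per box. With high probability, therefore,
\[T_2\le T^4+N^2LT^7\le\exp((\lambda+2\epsilon)/q).\qedhere\]
\end{proof}

\section{Discussion and open problems}\label{sec:disc}

\noindent 1. \emph{The critical window}. Our results say nothing when $q/p^2\to\alpha_c$. There the holes left by the $1$s may be much larger than $1/p$. Is there a narrow window in which the $1$s spread, but leave enough $0$s to stop the $2$s? We also do not know the numerical value of $\alpha_c$.

\bigskip
\noindent 2. \emph{The modified variant}. Theorem~\ref{thm:mod} gives the order of the threshold, but not a sharp constant. Contours can change their general direction at no extra cost in this variant, so a limiting model would probably not be oriented.

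\bigskip
\noindent 3. \emph{The competition rule}. In this rule $1$s and $2$s never change, and a $0$ takes state $i\in\{1,2\}$ if $i$ is the only nonzero state held by at least two of its neighbors. A double phase transition is proved in \cite[Section 6]{FGS}, where it is asked whether the logarithmic factors in its location can be removed. They can, and both transitions are sharp.

\begin{theorem}
Under the competition rule, with high probability the final state of the origin is $1$ if $\limsup q/p^2<\alpha_c$, and $2$ if $\limsup p/q^2<\alpha_c$. It is $0$ with high probability if both $\liminf q/p^2$ and $\liminf p/q^2$ exceed $\alpha_c$.
\end{theorem}

\begin{proof}
Property \eqref{eq:calm} holds for this rule. A calm site outside $O$ has at most one neighbor in $O$, so no tie occurs there while the nearby $2$s remain in $O$. The proof of Theorem~\ref{thm:poll} thus gives the first claim, and symmetry gives the second. Lemma~\ref{lem:protect} also holds for this rule. Applying Section~\ref{sec:block} to each of the two nonzero states gives the third claim.
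\end{proof}

\end{document}
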